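\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ee}{{\mathbb E}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\conj}{{\mathcal C}}
\newcommand{\one}{{\bf 1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Linear configurations in sets of fractional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\L}aba and Pramanik found 3-term arithmetic progressions in sets which carry a
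measure of nearly full dimension with power Fourier decay. We determine, in every
dimension, exactly which linear configurations with algebraic coefficients are
forced by such hypotheses. The criterion is that there be no bilinear relation
between the configuration and any of its Galois conjugates. In particular, their
theorem fails for 4-term progressions.
\end{abstract}

\section{Introduction}

\begin{definition}\label{def-config}
A {\em configuration} in $\rr^n$ is a tuple $\Phi=(\phi_1,\dots,\phi_k)$, $k\geq 2$, of
distinct linear maps from $\rr^d=\rr^n\times\rr^{d-n}$ to $\rr^n$, of the form
$\phi_j(x,u)=x+A_ju$, whose kernels have trivial intersection. A set
$E\subset\rr^n$ {\em contains} $\Phi$ if $\phi_1v,\dots,\phi_kv$ are distinct
points of $E$ for some $v\in\rr^d$.
\end{definition}

For example, the forms $x+au$, with $a$ ranging over a finite set $A\subset\rr$,
describe the affine copies of $A$. A set of positive Lebesgue measure contains
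every configuration. Full Hausdorff dimension is not enough: Keleti \cite{keleti}
showed that any given 3-point set can be avoided by a compact subset of $\rr$ of
dimension 1. {\L}aba and Pramanik \cite{LP} discovered that Fourier decay restores
the conclusion for 3-term progressions. They considered closed sets
$E\subset[0,1]^n$, with $n=1$, supporting a probability measure $\mu$ such that

\medskip

(A) $\mu(Q)\leq C_1r^\alpha$ for every cube $Q$ of side $r\leq 1$,

\medskip

(B) $|\wh\mu(m)|\leq C_2(n-\alpha)^{-B}|m|^{-\beta/2}$ for every $m\in\zz^n\setminus\{0\}$.

\medskip\noindent
Their theorem gives a progression in $E$ when $\beta>2/3$ and $\alpha$ is close
enough to 1 in terms of the other constants. We give this type of conclusion a name.

\begin{definition}\label{def-forced}
A configuration $\Phi$ is {\em forced by Fourier decay} if for all
$C_1,C_2,\beta>0$ and $B\geq0$ there is an $\epsilon_0>0$ with the following
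property: every closed set $E\subset[0,1]^n$ supporting a probability measure which
obeys (A) and (B), with $n-\epsilon_0<\alpha<n$, contains $\Phi$.
\end{definition}

Which configurations are forced by Fourier decay? The previous results give
sufficient conditions. Chan, {\L}aba and Pramanik \cite{CLP} treated non-degenerate
configurations with many free parameters, $d\geq n(k+1)/2$, for large enough
$\beta$. Henriot, {\L}aba and Pramanik \cite{HLP} allowed polynomial terms and, in
the cases they considered, arbitrarily small $\beta$. Carnovale \cite{carnovale}
obtained longer progressions from stronger, higher-order decay conditions. Recent
work on the 3-term case includes \cite{CS}; see also the notes \cite{bright}.
In the other direction, Shmerkin \cite{shmerkin} and Liang and Pramanik \cite{LiP}
constructed Salem sets of full dimension which avoid linear patterns. Their
examples avoid even 3-term progressions, so the constants in (A)--(B) must
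degenerate as $\alpha\to1$. They therefore do not bear on Definition
\ref{def-forced}.

We answer the question for all configurations with algebraic coefficients. Regard
each $\phi_j$ as an $n\times d$ matrix, and let $K\subset\rr$ be the field generated
by the entries of these matrices. A {\em twisted relation} for $\Phi$ consists of a
field embedding $\tau:K\to\cc$ and complex $n\times n$ matrices $M_1,\dots,M_k$, not
all zero, such that
\begin{equation}\label{e-twist}
\sum_{j=1}^k\phi_j^T\,M_j\,\tau(\phi_j)=0 .
\end{equation}
Here $\tau$ is applied to each entry.

\begin{theorem}\label{thm-main}
Let $\Phi$ be a configuration in $\rr^n$ with algebraic coefficients.

(i) If $\Phi$ has no twisted relation, then $\Phi$ is forced by Fourier decay.

(ii) If $\Phi$ has a twisted relation, then it is not. In fact, for any
$0<\alpha<n$, $0<\beta<1$, $C_1>1$ and $C_2>0$, there is a closed set
$E\subset[0,1]^n$ which does not contain $\Phi$, but supports a probability measure
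obeying (A) and (B) with $B=0$.
\end{theorem}

For affine copies of a finite set we do not need algebraicity. The next statement
settles, for sets obeying (A)--(B), the question of Iosevich from which \cite{LP}
began.

\begin{corollary}\label{cor-four}
Let $A\subset\rr$ be finite, $\#A\geq 2$. The affine copies of $A$ are forced by
Fourier decay if and only if $\#A\leq3$. If $\#A\geq4$, and in particular for 4-term
arithmetic progressions, the conclusion of Theorem \ref{thm-main}(ii) holds.
\end{corollary}

If $n=1$ and the coefficients are rational, the criterion in Theorem \ref{thm-main}
says that the quadratic forms $\phi_1^2,\dots,\phi_k^2$ are linearly independent.
This allows as many as $d(d+1)/2$ points, compared with $2d-1$ in \cite{CLP}. For
instance, for each $d$, Fourier decay forces $d$ points together with all of their
midpoints.

For irrational coefficients the squares do not decide the matter. Let $\theta$ be a
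real algebraic number, and consider the six points
\begin{equation}\label{e-example}
x\pm y\pm z,\qquad x+(\theta+1)y,\qquad x+(\theta-1)y .
\end{equation}
The matrices $\phi_j^T\tau(\phi_j)$ of the first four forms are a basis for the
symmetric $3\times3$ matrices with constant diagonal. A combination of the other two
can lie in this space only if it is a multiple of their difference, as one sees from
the first and last diagonal entries. The difference lies there exactly when
$\tau(\theta)=-\theta$. So the squares are independent for every $\theta\neq0$, but
{\em (\ref{e-example}) is forced by Fourier decay if and only if $-\theta$ is not a
Galois conjugate of $\theta$}. It is forced for $\theta=1$ and $\theta=2^{1/3}$, and
it is not forced for $\theta=2^{1/2}$.

The number-theoretic background is the theory of {\em true complexity}. Gowers and
Wolf \cite{GW1}, \cite{GW2} showed that a system of integer linear forms in
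$\zz/p\zz$ is controlled by Fourier coefficients precisely when the squares of the
forms are independent. Quadratic phases, as in Gowers's example \cite{gowers} for
4-term progressions, provide the obstruction. Their bounds are too weak for sets of
fractional dimension, where each scale costs a power and only a power saving can pay
for it. Polynomial bounds for integer scalar forms were obtained by Manners
\cite{manners1}, \cite{manners2}, for every order of complexity, by long chains of
Cauchy--Schwarz inequalities. When $n=1$ and $K=\qq$, his theorem could replace
Sections \ref{sec-fe} and \ref{sec-finite} below. For matrix patterns, obstructions
from non-symmetric bilinear forms appear in the work of Berger, Sah, Sawhney and
Tidor \cite{BSST} on popular differences.

Our main tool is a polynomial bound for systems of matrices over an arbitrary
commutative ring (Proposition \ref{prop-finite}). We prove it by the
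degree-lowering method of Peluse \cite{peluse} and Peluse and Prendiville \cite{PP}.
In their setting, one shows that the frequencies which arise lie on major arcs. A
linear configuration has resonances at all frequencies, so this is not possible
here. The new step is to show that the frequencies solve a functional equation whose
solutions are approximate homomorphisms. The coefficients act on such a map in two
ways, on its argument and on its value. This makes the equation a linear system over
$K\otimes_\qq K$, which is where the Galois conjugates enter. For part (ii), we
realize a twisted relation on the real line by means of Meyer's model sets
\cite{meyer}, and then remove configurations in countably many stages, as Keleti did.

Two questions are not settled here. We do not classify general configurations with
transcendental coefficients. Also, for $n\geq2$ our counterexamples have $\beta<1$,
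and faster decay may force further configurations. Our results say nothing about
Erd\H{o}s's problem on infinite patterns, which is also discussed in \cite{LP}; see
\cite{openai} for its recently solved geometric case.

We write $e(t)=e^{2\pi it}$ and $\wh\mu(\xi)=\int e(-\xi\cdot y)\,d\mu(y)$. The
letters $c,C$ denote positive constants which may change from line to line, $\#S$ is
the cardinality of $S$, and $\ee$ is the average over a finite set. Fourier
coefficients on finite groups are normalized as averages.

\section{Outline of the proof of Theorem \ref{thm-main}}\label{sec-outline}

Let $\Omega=[-1,2]^n$. For bounded functions supported in $\Omega$, define
$$
\Lambda(f_1,\dots,f_k)=\int_{\rr^d}\prod_{j=1}^kf_j(\phi_jv)\,dv .
$$
As in \cite{LP}, the main term comes from a Varnavides-type estimate.

\begin{proposition}\label{prop-varnavides}
Let $\Phi$ be any configuration. If $0\leq f\leq M$, $\supp f\subset\Omega$ and
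$\int f\geq\delta>0$, then $\Lambda(f,\dots,f)\geq c(\Phi,\delta,M)>0$.
\end{proposition}

\begin{proof}
The set $S=\{f\geq 3^{-n}\delta/2\}$ has measure at least $\delta/(2M)$. Let
$\delta'=5^{-n}\delta/(4M)$. By the density Hales--Jewett theorem \cite{FK}, there is
an $m$ such that every subset of $\{1,\dots,k\}^m$ of density at least $\delta'$
contains a combinatorial line. Choose independently $x$ uniformly from $[-2,3]^n$,
and $u_1,\dots,u_m$ uniformly from a ball in $\rr^d$ on which $|\phi_ju|\leq1/m$ for
all $j$. For each word $\omega\in\{1,\dots,k\}^m$, the point
$x+\sum_i\phi_{\omega_i}u_i$ lies in $S$ with probability at least $2\delta'$. With
probability at least $\delta'$, therefore, the words with this property have density
at least $\delta'$.

It follows that some fixed line consists of such words with probability at least
$\delta'(k+1)^{-m}$. If $I\neq\emptyset$ is the set of its variable positions, the
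corresponding points are $\phi_1v,\dots,\phi_kv$, where
$$
v=\Big(x+\sum_{i\notin I}\phi_{\omega_i}u_i,\ 0\Big)+\sum_{i\in I}u_i .
$$
The random vector $v$ has bounded density. Hence the set of $v$ with all
$\phi_jv\in S$ has measure bounded from below.
\end{proof}

The error terms are handled by the following estimate.

\begin{proposition}\label{prop-control}
Suppose that $\Phi$ has algebraic coefficients and no twisted relation. There are
$C,c>0$ such that, for all smooth $f_j$ supported in $\Omega$ with $|f_j|\leq1$,
$$
|\Lambda(f_1,\dots,f_k)|\leq C\min_j\|\wh{f_j}\|_\infty^{\,c}.
$$
\end{proposition}

We deduce it from a statement about finite modules. Denote the entries of $\phi_j$
by $\phi_j^{sa}$.

\begin{proposition}\label{prop-finite}
Let $\phi_1,\dots,\phi_k$, $k\geq2$, be $n\times d$ matrices over a commutative ring
$R$. Assume the following.

(H1) For all $i\neq j$ there is a $d\times n$ matrix $U$ over $R$ with $\phi_iU=0$
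and $\phi_jU=I$.

(H2) The $kn^2\times d^2$ matrix over $R\otimes_\zz R$ whose entry in row $(j,s,t)$
and column $(a,b)$ is $\phi_j^{sa}\otimes\phi_j^{tb}$ has a right inverse.

Then there are $C,c>0$ such that, for every finite $R$-module $X$ and all
$f_j:X^n\to\cc$ with $|f_j|\leq1$,
$$
\Big|\ee_{v\in X^d}\prod_{j=1}^kf_j(\phi_jv)\Big|\leq C\min_j\|\wh{f_j}\|_\infty^{\,c}.
$$
\end{proposition}

For part (ii) we need functions which exclude $\Phi$ and are very close to the
constant 1 on the Fourier side. A {\em box} is a product of intervals. We call a
function {\em piecewise smooth} if it is a finite sum of products of smooth
functions with indicators of boxes.

\begin{proposition}\label{prop-filter}
Suppose that $\Phi$ has algebraic coefficients and a twisted relation, or that $n=1$
and $\phi_1^2,\dots,\phi_k^2$ are linearly dependent over $\rr$. Then there is an
$A\geq1$ with the following property. For all $0<\beta<1$ and $\epsilon>0$ there are
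piecewise smooth functions $F_1,\dots,F_k:[0,1]^n\to[0,A]$ such that

(a) there is no $v\in\rr^d$ with $\phi_jv\in\supp F_j$ for all $j$;

(b) for every $j$, every box $I\subset[0,1]^n$ and every $\xi\in\rr^n$,
$$
\Big|\int_I(F_j(y)-1)\,e(-\xi\cdot y)\,dy\Big|\leq\epsilon(1+|\xi|)^{-\beta/2}.
$$
\end{proposition}

Proposition \ref{prop-finite} is proved in Sections \ref{sec-fe} and
\ref{sec-finite}, and Proposition \ref{prop-control} in Section \ref{sec-transfer}.
Section \ref{sec-positive} completes the proof of Theorem \ref{thm-main}(i).
Proposition \ref{prop-filter} and part (ii) are proved in Section \ref{sec-examples}.

\section{A functional equation}\label{sec-fe}

We prove Proposition \ref{prop-finite} by induction on $k$. Both (H1) and (H2) are
inherited by subsystems. In this section we assume that $k\geq4$ and that the
proposition holds for any $k-1$ of the matrices $\phi_j$.

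Let $Y=X^n$. By (H1), each $\phi_j$ maps $X^d$ onto $Y$. We write dual groups
additively, and denote by $\chi_\zeta$ the character indexed by $\zeta$. The dual
group $\wh X$ is an $R$-module, $\wh Y=\wh X^n$, and
$\chi_\zeta(\phi_jv)=\chi_{\phi_j^T\zeta}(v)$.

Let $0<\eta\leq1/2$. We write $a\gtrapprox b$ for $a\geq\eta^Cb$, where $C$ may depend
on $R$ and the $\phi_j$ but not on $X$ or $\eta$. A subset of a finite group is {\em
dense} if its density is $\gtrapprox1$, and {\em few} means at most $\eta^{-C}$. A map
$\psi$ between finite abelian groups is {\em negligible} if it takes few values. It is
an {\em approximate homomorphism} if $\psi(x+y)-\psi(x)-\psi(y)$ takes few values.
Both classes are closed under addition, and under composition with homomorphisms on
either side.

If $W$ is a dense subset of a group $G$, then
\begin{equation}\label{e-cover}
G=T+W-W\quad\hbox{for a set $T$ with few elements.}
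\end{equation}
Indeed, take a maximal $T$ for which the translates $t+W$ are disjoint. It follows
that {\em an approximate homomorphism which takes few values on a dense set is
negligible.}

The next lemma is a standard argument, essentially due to Ruzsa (see \cite{green}).
An {\em additive quadruple} in a set $\Gamma$ is a solution of
$\gamma_1+\gamma_2=\gamma_3+\gamma_4$ in $\Gamma$.

\begin{lemma}\label{lemma-bsg}
Let $S\subset Y$ and $\zeta:S\to\wh Y$. Suppose that the graph of $\zeta$ has
$\gtrapprox(\#Y)^3$ additive quadruples. Then there are a set $S'\subset S$, dense in
$Y$, and an approximate homomorphism $\psi:Y\to\wh Y$, such that $\zeta-\psi$ takes
few values on $S'$.
\end{lemma}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} gives a dense set
$S'\subset S$ such that the graph $\Gamma$ of $\zeta$ over $S'$ obeys
$\#(\Gamma+\Gamma)\leq L\,\#\Gamma$ with $L\leq\eta^{-C}$. By the Pl\"unnecke--Ruzsa
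inequality \cite[Section 6.5]{TV}, the iterated sumsets obey
$\#(a\Gamma-b\Gamma)\leq L^{a+b}\#\Gamma$. If $\{y\}\times Z\subset a\Gamma-b\Gamma$,
then $\Gamma+(\{y\}\times Z)$ has $\#\Gamma\,\#Z$ elements, since $\Gamma$ is a graph.
So each fibre of $a\Gamma-b\Gamma$ over a point of $Y$ has at most $L^{a+b+1}$
elements.

By (\ref{e-cover}), write each $y\in Y$ as $y=t_y+s-s'$ with $t_y\in T$ and
$s,s'\in S'$. Set $\psi(y)=\zeta(s)-\zeta(s')$, so that
$(y-t_y,\psi(y))\in\Gamma-\Gamma$. Then $\psi(x+y)-\psi(x)-\psi(y)$ lies in a fibre of
$3\Gamma-3\Gamma$ over $T+T-T$. For $y\in S'$, the difference $\zeta(y)-\psi(y)$ lies
in a fibre of $2\Gamma-\Gamma$ over $T$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lemma-fe}
Let $\zeta_1,\dots,\zeta_k:Y\to\wh Y$, and let $W\subset X^d$ have density at least
$\eta$. Suppose that
\begin{equation}\label{e-fe}
\sum_{j=1}^k\phi_j^T\zeta_j(\phi_jw)=0\qquad\hbox{for all }w\in W.
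\end{equation}
Then $\zeta_1(\phi_1w)$ is constant on a subset of $W$ which is dense in $X^d$.
\end{lemma}

\begin{proof}
We first show that each $\zeta_j$ is close to an approximate homomorphism. Fix $j$.
Choose any $i\neq j$, and let $U$ be as in (H1). Multiplying (\ref{e-fe}) by $U^T$
eliminates the $i$-th term:
$$
\sum_{l\neq i}(\phi_lU)^T\zeta_l(\phi_lw)=0,\qquad w\in W.
$$
Let $S$ be the set of $y\in Y$ such that $W$ has relative density at least $\eta/2$
in $\phi_j^{-1}(y)$. Then $\{w\in W:\phi_jw\in S\}$ has density at least $\eta/2$. For
$\theta\in Y$, put $g_l^\theta(y)=\chi_{(\phi_lU)^T\zeta_l(y)}(\theta)$ for $l\neq i,j$,
and $g_j^\theta(y)=\one_S(y)\chi_{\zeta_j(y)}(\theta)$. By orthogonality of characters,
$$
\ee_\theta\,\ee_w\prod_{l\neq i}g_l^\theta(\phi_lw)\geq\eta/2 .
$$
The inductive hypothesis gives $\ee_\theta\|\wh{g_j^\theta}\|_\infty\gtrapprox1$, and
so $\ee_\theta\sum_\xi|\wh{g_j^\theta}(\xi)|^4\gtrapprox1$. The last expression is
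$(\#Y)^{-3}$ times the number of additive quadruples in the graph of $\zeta_j$ over
$S$. Let $S'$ and $\psi_j$ be given by Lemma \ref{lemma-bsg}. Since $S'\subset S$, the
set $\{w\in W:\phi_jw\in S'\}$ is dense.

Replace $W$ by this set and $\eta$ by its density, and repeat for the next value of
$j$. After $k$ steps we have a dense set $W'\subset W$ and approximate homomorphisms
$\psi_j$ such that each $(\zeta_j-\psi_j)(\phi_jw)$ takes few values on $W'$. By
(\ref{e-fe}), the approximate homomorphism
$$
\Psi(w)=\sum_{j=1}^k\phi_j^T\psi_j(\phi_jw)
$$
takes few values on $W'$. Hence $\Psi$ is negligible on all of $X^d$.

Let $\psi_j^{st}:X\to\wh X$ be the $s$-th component of the restriction of $\psi_j$ to
the $t$-th coordinate axis. The $s$-th component of $\psi_j(y)$ differs from
$\sum_t\psi_j^{st}(y_t)$ by a negligible map. Taking the $a$-th component of $\Psi$ on
the $b$-th axis, we see that
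\begin{equation}\label{e-bimodule}
x\mapsto\sum_{j,s,t}\phi_j^{sa}\,\psi_j^{st}(\phi_j^{tb}x)
\quad\hbox{is negligible for all $a,b$.}
\end{equation}

Let a pair $(r,r')\in R\times R$ act on approximate homomorphisms $\psi:X\to\wh X$ by
$\psi\mapsto r\psi(r'\,\cdot\,)$. This action is multiplicative and preserves
negligible maps. It is additive in $r$ and in $\psi$, and it is additive in $r'$ up to
a negligible map. Any identity in $R\otimes_\zz R$ follows from finitely many
instances of biadditivity. It therefore holds for this action up to a negligible map,
with an exponent $C$ depending only on the identity. Now (\ref{e-bimodule}) says that
the row vector $(\psi_j^{st})$ is annihilated, up to negligible maps, by the matrix in
(H2). Applying a fixed right inverse shows that every $\psi_j^{st}$ is negligible.

Thus $\psi_1$ is negligible, and $\zeta_1(\phi_1w)$ takes few values on $W'$. One of
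these values is taken on a dense set.
\end{proof}

\section{Proof of Proposition \ref{prop-finite}}\label{sec-finite}

In this section $\Lambda$ denotes the average in Proposition \ref{prop-finite}, and
$\conj$ denotes complex conjugation. For $f:Y\to\cc$ and $h\in Y^r$, let
$$
\Delta_hf(y)=\prod_{\omega\in\{0,1\}^r}\conj^{r-|\omega|}f(y+\omega\cdot h),\qquad
\|f\|_{U^r}^{2^r}=\ee_{y,h}\Delta_hf(y).
$$
We have $\|f\|_{U^1}\leq\|\wh f\|_\infty$, and
$\|f\|_{U^2}^4=\sum|\wh f|^4\leq\|\wh f\|_\infty^2$ when $|f|\leq1$.

Let $G,b_1,\dots,b_r$ be functions on a product of $r$ finite sets, with $|b_i|\leq1$
and $b_i$ independent of the $i$-th variable. Then $r$ applications of
Cauchy--Schwarz give
\begin{equation}\label{e-box}
\Big|\ee_wG(w)\prod_{i=1}^rb_i(w)\Big|^{2^r}\leq
\ee_{w^0,w^1}\prod_{\omega\in\{0,1\}^r}\conj^{|\omega|}G(w^\omega),
\end{equation}
where $w^\omega=(w_1^{\omega_1},\dots,w_r^{\omega_r})$. If
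$G(h)=f(y+h_1+\dots+h_r)$, the right side equals $\|f\|_{U^r}^{2^r}$.

Fix $j$, and for each $i\neq j$ choose $U_i$ as in (H1). Replace $v$ by
$v+\sum_{i\neq j}U_ih_i$, and average over $h_i\in Y$. The factor $f_i$ does not
depend on $h_i$, so (\ref{e-box}) yields
\begin{equation}\label{e-gvn}
|\Lambda(f_1,\dots,f_k)|\leq\|f_j\|_{U^{k-1}} .
\end{equation}
This proves the proposition for $k\leq3$. From now on we assume that $k\geq4$ and that
the proposition holds for $k-1$ matrices, and we use the conventions of Section
\ref{sec-fe}.

We note first that, for all $\zeta\in\wh Y$ and $|g_j|\leq1$,
\begin{equation}\label{e-char}
|\Lambda(\chi_\zeta,g_2,\dots,g_k)|\leq C\min_{j\geq2}\|\wh{g_j}\|_\infty^{\,c}.
\end{equation}
Indeed, the left side vanishes unless $\chi_\zeta\circ\phi_1$ is trivial on the common
kernel of $\phi_2,\dots,\phi_k$. In that case $\chi_\zeta\circ\phi_1$ is a product of
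characters of $\phi_2v,\dots,\phi_kv$. These can be absorbed into the $g_j$ without
changing $\|\wh{g_j}\|_\infty$, and the inductive hypothesis applies.

\begin{lemma}\label{lemma-replace}
Let $W\subset X^d$ and $\zeta_1:Y\to\wh Y$. For $2\leq j\leq k$ and $h\in Y$, let
$g_{j,h}:Y\to\cc$ obey $|g_{j,h}|\leq1$. Suppose that
$$
\ee_w\one_W(w)\,
\big|\Lambda(\chi_{\zeta_1(\phi_1w)},g_{2,\phi_2w},\dots,g_{k,\phi_kw})\big|\gtrapprox1 .
$$
Then $\zeta_1(\phi_1w)$ is constant on a subset of $W$ which is dense in $X^d$.
\end{lemma}

\begin{proof}
We claim that, for any $j\geq2$, the hypothesis remains true when the family
$g_{j,h}$ is replaced by a suitable family of characters $\chi_{\zeta_j(h)}$. Write the
form inside the absolute value as $\ee_y\,g_{j,\phi_jw}(y)D_w(y)$, where $D_w$ is the
average of the other factors over $\phi_jv=y$. Choose unimodular $c(w)$ which remove
the absolute values. Let $D^h$ be the average of $c(w)\one_W(w)D_w$ over $\phi_jw=h$.
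Then $|D^h|\leq1$, and
$$
\ee_h\|D^h\|_2\geq\ee_h\ee_y\,g_{j,h}(y)D^h(y)\gtrapprox1 .
$$
The quantity $\|D^h\|_2^2=\ee_y\overline{D^h}(y)D^h(y)$ is a weighted average of forms
having a character in the first place and $\overline{D^h}$ in the $j$-th place. By
(\ref{e-char}), it is at most $C\|\wh{D^h}\|_\infty^{\,c}$. We can therefore choose
$\zeta_j(h)$ so that $\ee_h|\ee_y\chi_{\zeta_j(h)}(y)D^h(y)|\gtrapprox1$. Expanding
$D^h$ and using the triangle inequality proves the claim.

Apply the claim for $j=2,\dots,k$ in turn. When all the entries are characters, the
form equals 1 if $\sum_j\phi_j^T\zeta_j(\phi_jw)=0$, and 0 otherwise. So (\ref{e-fe})
holds on a dense subset of $W$, and Lemma \ref{lemma-fe} applies.
\end{proof}

Now suppose that $|\Lambda(f_1,\dots,f_k)|\geq\eta$. Let
$P(v)=\prod_{j\geq2}f_j(\phi_jv)$, and let $F(y)$ be the average of $P$ over
$\phi_1v=y$. Then $\Lambda(f,f_2,\dots,f_k)=\ee_yf(y)F(y)$ for every $f$. Taking
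$f=f_1$, then $f=\overline F$, and using (\ref{e-gvn}), we get
\begin{equation}\label{e-start}
\eta^2\leq\|F\|_2^2\leq\|F\|_{U^{k-1}} .
\end{equation}

\begin{lemma}\label{lemma-lower}
If $1\leq r\leq k-3$ and $\|F\|_{U^{r+2}}\gtrapprox1$, then $\|F\|_{U^{r+1}}\gtrapprox1$.
\end{lemma}

\begin{proof}
We have $\|F\|_{U^{r+2}}^{2^{r+2}}=\ee_{h\in Y^r}\|\Delta_hF\|_{U^2}^4$. So there are a
dense set $H\subset Y^r$ and a map $\xi:Y^r\to\wh Y$ such that
\begin{equation}\label{e-H}
\big|\ee_y\Delta_hF(y)\chi_{\xi(h)}(y)\big|\gtrapprox1,\qquad h\in H.
\end{equation}
Choose $c(h)$, unimodular on $H$ and zero elsewhere, which removes the absolute
value. Substitute $y=\phi_1v$ and $h=\phi_1w:=(\phi_1w_1,\dots,\phi_1w_r)$, with
$v,w_i\in X^d$. The factor of $\Delta_hF(y)$ with $\omega=(1,\dots,1)$ may be replaced by
$P(v+w_1+\dots+w_r)$, because all the other factors depend on $v$ only through
$\phi_1v$. Each remaining factor of $\Delta_hF(y)$ is independent of some $w_i$. For
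fixed $v$, apply (\ref{e-box}) with
$$
G(w)=c(\phi_1w)\,\chi_{\xi(\phi_1w)}(\phi_1v)\,P(v+w_1+\dots+w_r).
$$
Averaging in $v$ and using Jensen's inequality, we obtain
\begin{equation}\label{e-interchange}
\ee_{w^0,w^1}\one_H(\phi_1w^0)\,
\big|\Lambda(\chi_{\partial\xi},g_2,\dots,g_k)\big|\gtrapprox1,
\end{equation}
where
$$
\partial\xi=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\xi(\phi_1w^\omega),\qquad
g_j(y)=\prod_{\omega\in\{0,1\}^r}\conj^{|\omega|}
f_j\Big(y+\sum_{i=1}^r\phi_jw_i^{\omega_i}\Big).
$$

Let $\mathbf p$ denote all the variables $w_i^0,w_i^1$ other than $w_1^0$. For a dense
set of $\mathbf p$, the average over $w_1^0$ in (\ref{e-interchange}) is $\gtrapprox1$.
When $\mathbf p$ is fixed, $\partial\xi$ depends only on $\phi_1w_1^0$, and $g_j$
depends only on $\phi_jw_1^0$. Thus Lemma \ref{lemma-replace} applies in the variable
$w_1^0$. It gives a function $z(\mathbf p)$ such that
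\begin{equation}\label{e-lowrank}
\phi_1w^0\in H\quad\hbox{and}\quad\partial\xi=z(\mathbf p)
\end{equation}
for a dense set of $(w^0,w^1)$.

Choose $U$ with $\phi_1U=I$, and write $w_i^0=Uh_i+\kappa_i$ with $h_i\in Y$ and
$\kappa_i\in\ker\phi_1$. Fix $w^1$ and the $\kappa_i$ so that (\ref{e-lowrank}) holds
for all $h$ in a dense set $H'\subset H$. Now $z(\mathbf p)$ does not depend on $h_1$.
The term of $\partial\xi$ with $\omega=0$ is $\xi(h)$, and every other term is
independent of some $h_i$. Hence on $H'$ the map $\xi$ agrees with a sum
$\xi^*=\xi_1+\dots+\xi_r$, where $\xi_i:Y^r\to\wh Y$ is independent of $h_i$. By
(\ref{e-H}),
$$
\ee_h\big|\ee_y\Delta_hF(y)\chi_{\xi^*(h)}(y)\big|^2
=\ee_y\,\ee_{h_0,h}\,\Delta_hF(y+h_0)\overline{\Delta_hF(y)}
\prod_{i=1}^r\chi_{\xi_i(h)}(h_0)\gtrapprox1 .
$$
Apart from $F(y+h_0+h_1+\dots+h_r)$, each factor here is independent of one of
$h_0,\dots,h_r$. By (\ref{e-box}), the average is at most $\|F\|_{U^{r+1}}$.
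\end{proof}

From (\ref{e-start}) and Lemma \ref{lemma-lower} we get $\|F\|_{U^2}\gtrapprox1$. So
$|\Lambda(\chi_\zeta,f_2,\dots,f_k)|=|\ee_y\chi_\zeta(y)F(y)|\gtrapprox1$ for some
$\zeta$. By (\ref{e-char}), $\|\wh{f_j}\|_\infty\gtrapprox1$ for all $j\geq2$. The case
$j=1$ follows by relabelling. This completes the induction.
\hfill$\square$

\section{Proof of Proposition \ref{prop-control}}\label{sec-transfer}

The rows of $\phi_1,\dots,\phi_k$ span $K^d$. After a change of variables in
$GL_d(K)$, we may assume that $d$ of them are the standard basis vectors. This
multiplies $\Lambda$ by a constant and creates no twisted relation.

We check that (H1) and (H2) hold over $K$. If $(\phi_i,\phi_j)$ did not map $K^d$ onto
$K^{2n}$, there would be non-zero row vectors $\ell,\ell'$ with
$\ell\phi_i=\ell'\phi_j$. Then $M_i=\ell^T\ell$ and $M_j=-\ell'^T\ell'$ would give a
relation (\ref{e-twist}) with $\tau$ the inclusion. This proves (H1).

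The ring $K\otimes_\qq K$ is a finite product of fields. Each factor can be embedded in
$\cc$ so that $a\otimes b$ is sent to $a\,\tau(b)$, for some embedding $\tau$ of $K$.
The image of the matrix in (H2) has entries $\phi_j^{sa}\tau(\phi_j^{tb})$, and a
linear dependence among its rows is precisely a relation (\ref{e-twist}). So the
matrix has a right inverse over every factor, which proves (H2).

Let $\oo$ be the ring of integers of $K$. Clearing denominators, we find an integer $q$
such that $q\phi_j$ has entries in $\oo$ for every $j$, and (H1)--(H2) hold over
$R=\oo[1/q]$. For primes $p\nmid q$, the ring $X=\oo/p\oo$ is a finite $R$-module.

Let $D=[K:\qq]$. Then $\oo$ is a lattice in the $D$-dimensional algebra
$K\otimes_\qq\rr=\rr\times K'$, whose first factor corresponds to the inclusion
$K\subset\rr$. Fix a smooth compactly supported function $b:(K')^n\to[0,1]$ with
$b(0)=1$. Put $\tilde f_j(y,y')=f_j(y)b(y')$, and define $g_j:X^n\to\cc$ by
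$$
g_j(\lambda+p\oo^n)=\sum_{\lambda'\in\lambda+p\oo^n}\tilde f_j(L\lambda'/p).
$$
Here $L$ is a large constant, independent of $p$ and of the $f_j$. For large $L$ the
sum has at most one non-zero term, so $|g_j|\leq1$.

The map $v\mapsto(\phi_jv)_j$ identifies $X^d$ with the set of solutions in $X^{kn}$ of
a fixed system of linear equations with coefficients in $\oo$. These equations express
$q$ times each row in terms of the $d$ basic rows. If $L$ is large, a vector
$\lambda\in\oo^{kn}$ of size $O(p/L)$ which solves the system modulo $p$ solves it
exactly. The exact solutions form a lattice $\Gamma$ of full rank in
$\{(\phi_jv)_j:v\in(\rr\times K')^d\}$. Thus
$$
\ee_{v\in X^d}\prod_jg_j(\phi_jv)=p^{-Dd}\sum_{\lambda\in\Gamma}
\prod_j\tilde f_j(L\lambda_j/p).
$$
This is a Riemann sum. Its limit as $p\to\infty$ is a positive constant multiple of
$$
\Lambda(f_1,\dots,f_k)\int_{(K')^d}\prod_jb(\phi_jv')\,dv' ,
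$$
and the last integral is positive and independent of the $f_j$.

By Poisson summation, each Fourier coefficient of $g_j$ is a constant multiple of the
sum of the Fourier transform of $\tilde f_j$ over a coset of a lattice with spacing at
least $cp/L$. One term of this sum is bounded by $C\|\wh{f_j}\|_\infty$. The sum of the
others tends to 0 uniformly, since $\tilde f_j$ is a Schwartz function. So
$\limsup_{p\to\infty}\|\wh{g_j}\|_\infty\leq C\|\wh{f_j}\|_\infty$. The constants in
Proposition \ref{prop-finite} do not depend on $X$, and the result follows on letting
$p\to\infty$.
\hfill$\square$

\section{Proof of Theorem \ref{thm-main}(i)}\label{sec-positive}

We may assume that $C_1,C_2\geq1$, $\beta\leq1$ and $\epsilon:=n-\alpha\leq1/2$.
Constants in this section may depend on $\Phi,C_1,C_2,B,\beta$, but not on $\alpha$ or
$\mu$.

Fix a smooth $\psi\geq0$ of integral 1, supported in the ball of radius $1/2$, and let
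$\psi_N(y)=N^n\psi(Ny)$. For a smooth function $0\leq\chi\leq1$ with compact support in
$(0,1)^n$, and for $N\geq1$, put $f_N^\chi=(\chi\mu)*\psi_N$. By (A),
\begin{equation}\label{e-sup}
0\leq f_N^\chi\leq CN^\epsilon .
\end{equation}
We have $\wh{\chi\mu}(\xi)=\sum_m\wh\chi(\xi-m)\wh\mu(m)$, so that
$|\wh{\chi\mu}(\xi)|\leq C_\chi\epsilon^{-B}(1+|\xi|)^{-\beta/2}$ by (B). Since
$|\wh{\psi_{2N}}(\xi)-\wh{\psi_N}(\xi)|\leq C\min(1,|\xi|/N)$, the Fourier transform of
$f_{2N}^\chi-f_N^\chi$ is bounded by $C_\chi\epsilon^{-B}N^{-\beta/2}$.

Given cutoffs $\chi_1,\dots,\chi_k$ of this kind, let
$\Lambda_N=\Lambda(f_N^{\chi_1},\dots,f_N^{\chi_k})$. Changing one entry at a time and
applying Proposition \ref{prop-control}, we get
$$
|\Lambda_{2N}-\Lambda_N|\leq C'N^{k\epsilon}\big(\epsilon^{-B}N^{-\beta/2}\big)^c,
$$
where $C'$ depends also on the cutoffs. Let $N_0=\exp(1/\epsilon)$. If
$k\epsilon\leq c\beta/4$, summing a geometric series gives
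\begin{equation}\label{e-tail}
|\Lambda_N-\Lambda_{N_0}|\leq C'\epsilon^{-Bc}\exp(-c\beta/(4\epsilon)),
\qquad N=2^iN_0,\ i\geq0 .
\end{equation}

We now choose the cutoffs. By (A), the $r$-neighbourhood of the boundary of $[0,1]^n$
has mass at most $Cr^{1/2}$. So there is a fixed cutoff $\chi$ with
$\int\chi\,d\mu\geq1/2$. By (\ref{e-sup}), the function $f=f_{N_0}^\chi$ is bounded by a
constant, and Proposition \ref{prop-varnavides} gives $\Lambda(f,\dots,f)\geq c_1$. The
$\phi_j$ are distinct. We may therefore fix $\delta>0$ so that those $v$ for which
$|\phi_iv-\phi_jv|\leq\delta$ for some $i\neq j$ contribute at most $c_1/2$ to
$\Lambda(f,\dots,f)$.

Write $\chi$ as a sum of a fixed number of non-negative smooth cutoffs whose supports
have diameter at most $\delta/4$, and expand $\Lambda(f,\dots,f)$ accordingly. If
$\epsilon$ is small, then $N_0^{-1}\leq\delta/4$, and the terms in which two supports
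meet have sum at most $c_1/2$. Hence there are cutoffs $\chi_1,\dots,\chi_k$ from our
fixed finite family, with pairwise disjoint supports, for which
$\Lambda_{N_0}\geq c_2>0$.

For small enough $\epsilon$, (\ref{e-tail}) now shows that $\Lambda_N\geq c_2/2$ for all
$N=2^iN_0$. So for each such $N$ there is a $v$ with $\phi_jv$ within distance $1/N$ of
$E\cap\supp\chi_j$ for every $j$. These $v$ stay in a bounded set. Any limit point has
$\phi_jv\in E\cap\supp\chi_j$ for all $j$, and these $k$ points are distinct.
\hfill$\square$

\bigskip

{\bf Remark.} This section used algebraicity only through Proposition
\ref{prop-control}. For three forms $x+a_ju$ with distinct real $a_j$, the form
$\Lambda(f_1,f_2,f_3)$ is a constant multiple of $\int\prod_j\wh{f_j}(c_j\xi)\,d\xi$ with
all $c_j\neq0$. The estimate of that proposition then follows from Cauchy--Schwarz and
Plancherel. This is the familiar case, and it proves the positive half of Corollary
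\ref{cor-four}.

\section{A construction of avoiding sets}\label{sec-examples}

We first prove Proposition \ref{prop-filter}. Fix a smooth 1-periodic function
$\rho\geq0$ of mean 1, supported in $[\frac1{4k},\frac1{2k}]+\zz$. A sum of at least one
and at most $k$ points of $\supp\rho$ is never an integer. Let $N$ be a large parameter.

\bigskip

\noindent{\it Dependent squares.} Suppose that $n=1$ and $\sum_jc_j\phi_j^2=0$, with real
$c_j$ not all zero. Put $F_j(y)=\rho(Nc_jy^2)$ if $c_j\neq0$, and $F_j=1$ otherwise. Then
(a) holds, because $\sum_jNc_j(\phi_jv)^2=0$.

For $m\neq0$ and $c_j\neq0$, van der Corput's lemma bounds
$\int_Ie(mNc_jy^2-\xi y)\,dy$ by $C(|m|N)^{-1/2}$. It also gives the bound $C/|\xi|$ when
$|\xi|\geq C|m|N$. The integral is therefore $O((N+|\xi|)^{-1/2})$ in all cases. Summing
the Fourier series of $\rho$ gives (b) for large $N$.

\bigskip

\noindent{\it A twisted relation.} Now assume (\ref{e-twist}), with $K$ a number field.
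We may suppose that $\tau$ is not the inclusion. To arrange this, adjoin to $K$ a square
root $\sqrt q\notin K$ of a prime, and extend $\tau$ by $\sqrt q\mapsto-\sqrt q$. Let
$\oo$ be the ring of integers of $K$, and let
$$
{\mathcal L}=\{\lambda\in\oo:\ |\sigma(\lambda)|\leq C_0
\hbox{ for every embedding $\sigma$ other than the inclusion}\}.
$$
Since $\oo$ is a lattice in $K\otimes_\qq\rr$, the set ${\mathcal L}\subset\rr$ has bounded
gaps if $C_0$ is large. Its points are also uniformly separated, because a non-zero
algebraic integer has norm at least 1 in absolute value.

For $y\in[0,1]^n$, let $\lambda(y)\in{\mathcal L}^n$ be obtained by rounding each
coordinate of $Ny$ down to ${\mathcal L}$. The level sets of $\lambda(y)$ are boxes with
sides at most $C/N$, which we call {\em cells}. Each coordinate of $\lambda(y)$ takes at
most $CN$ values. The first lemma says that rounding preserves the configuration up to
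finitely many ``carries''.

\begin{lemma}\label{lemma-carry}
There is a finite set ${\mathcal G}\subset(K^n)^k$, independent of $N$, with the following
property. Suppose that $y_j=\phi_jv$ lies in the closure of the cell labelled $\lambda_j$,
for $j=1,\dots,k$. Then for some $\gamma\in{\mathcal G}$,
\begin{equation}\label{e-carry}
\sum_{j=1}^ky_j^TM_j\,\tau(\lambda_j-\gamma_j)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a $K$-linear projection $T$ of $(K^n)^k$ with kernel $\{(\phi_j\nu)_j:\nu\in K^d\}$. Put
$\lambda=(\lambda_j)_j$, $y=(y_j)_j$ and $\gamma=T\lambda$. As a real matrix, $T$ annihilates
$y$, so $\gamma=T(\lambda-Ny)$ is bounded. Its other conjugates are bounded by the
definition of ${\mathcal L}$, and its entries have a fixed common denominator. Hence $\gamma$
lies in a fixed finite set.

We have $\lambda-\gamma\in\ker T$, so $\lambda_j-\gamma_j=\phi_j\nu$ for some $\nu\in K^d$.
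The left side of (\ref{e-carry}) is then
$v^T\big(\sum_j\phi_j^TM_j\tau(\phi_j)\big)\tau(\nu)=0$.
\end{proof}

\begin{lemma}\label{lemma-separation}
There is a $z\in\cc$, $|z|=1$, such that the following holds for every non-zero entry $a$
of any $M_j$. Each interval of length $1/N$ contains $\re(za\tau(\lambda))$ for at most
$C\log N$ of the points $\lambda\in{\mathcal L}$ with $|\lambda|\leq2N$.
\end{lemma}

\begin{proof}
Let ${\mathcal D}$ be the set of differences of such points. It suffices to bound the number
of $\lambda\in{\mathcal D}\setminus\{0\}$ with $|\re(za\tau(\lambda))|\leq1/N$. For $z$ uniform
on the unit circle, a given $\lambda$ has this property with probability at most
$C/(N|\tau(\lambda)|)$.

Consider the elements of ${\mathcal D}$ with $|\tau(\lambda)|\leq r$; they include 0. The
difference of two distinct ones has norm at least 1 in absolute value, so they are
$(c/r)$-separated in $\rr$. At most $CNr$ of them are therefore non-zero. In particular,
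$c/N\leq|\tau(\lambda)|\leq2C_0$ on ${\mathcal D}\setminus\{0\}$. Summing over dyadic $r$, we
find that the expected number is $O(\log N)$. There are finitely many entries $a$, so one
choice of $z$ works for all of them.
\end{proof}

Let $(\kappa_\gamma)_{\gamma\in{\mathcal G}}$ be real algebraic numbers which are linearly
independent over $\qq$. By Liouville's inequality, $|m\cdot\kappa|\geq c|m|^{-C}$ for all
$m\in\zz^{\mathcal G}\setminus\{0\}$. Put $F_j=1$ if $M_j=0$, and otherwise
$$
F_j(y)=\prod_{\gamma\in{\mathcal G}}
\rho\Big(N^2\kappa_\gamma\re\big[z\,y^TM_j\,\tau(\lambda(y)-\gamma_j)\big]\Big).
$$
These functions are piecewise smooth, and bounded independently of $N$.

Suppose that $y_j=\phi_jv\in\supp F_j$ for all $j$. Then each $y_j$ lies in the closure of a
cell $\lambda_j$ with the following property: if $M_j\neq0$, all the arguments of $\rho$
above, computed with $\lambda(y)=\lambda_j$, lie in $\supp\rho$. For the $\gamma$ given by
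Lemma \ref{lemma-carry}, these arguments add up to 0 as $j$ varies. This is impossible, so
(a) holds.

To prove (b), fix $j$ with $M_j\neq0$ and expand each factor in a Fourier series. This
writes $F_j-1$ as a sum over $m\in\zz^{\mathcal G}\setminus\{0\}$, with rapidly decreasing
coefficients, of the functions $e(y\cdot\omega_{\lambda(y)})$. Here
$$
\omega_\lambda=N^2(m\cdot\kappa)\re[zM_j\tau(\lambda)]+\omega^0,
\qquad|\omega_\lambda|\leq C|m|N^2,
$$
and $\omega^0$ does not depend on $\lambda$. Let
$J_m=\int_Ie(y\cdot(\omega_{\lambda(y)}-\xi))\,dy$. For any coordinate $s$, the cell
$\lambda$ contributes to $J_m$ at most
\begin{equation}\label{e-cell}
CN^{1-n}\min\big(N^{-1},\,|(\omega_\lambda-\xi)_s|^{-1}\big).
\end{equation}

Choose $s,t$ with $M_j^{st}\neq0$, and fix all coordinates of $\lambda$ other than the
$t$-th. By Lemma \ref{lemma-separation}, each interval of length $N$ contains
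$(\omega_\lambda)_s$ for at most $C|m|^C\log N$ of the $O(N)$ values of the $t$-th
coordinate. Summing (\ref{e-cell}) over this coordinate and then over the others, we get
$$
|J_m|\leq C|m|^C(\log N)^2N^{-1}.
$$
If $|\xi|$ exceeds a large multiple of $|m|N^2$, we instead use (\ref{e-cell}) with $s$ the
largest coordinate of $\xi$. This gives $|J_m|\leq CN/|\xi|$. In both cases
$$
|J_m|\leq C|m|^C(\log N)^2(N^2+|\xi|)^{-1/2}.
$$
Summing over $m$, we obtain (b) with $\epsilon=C(\log N)^2N^{\beta-1}$, which tends to 0 as
$N\to\infty$. This proves Proposition \ref{prop-filter}.
\hfill$\square$

\bigskip

\noindent{\it Proof of Theorem \ref{thm-main}(ii) and Corollary \ref{cor-four}.} The squares
of four or more linear forms in two variables are linearly dependent. It therefore suffices
to construct $E$ under either hypothesis of Proposition \ref{prop-filter}.

List all $k$-tuples $(I_1,\dots,I_k)$ of pairwise disjoint closed boxes in $[0,1]^n$ with
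rational vertices and non-empty interiors. Let $\epsilon_1,\epsilon_2,\dots$ be small
positive numbers, and start with $g_0=1$ on $[0,1]^n$. Suppose that a piecewise smooth
$g_{i-1}$ has been defined, and let $(I_1,\dots,I_k)$ be the $i$-th tuple. Put
$g_i=g_{i-1}F_j$ on $I_j$, and $g_i=g_{i-1}$ elsewhere, with the $F_j$ given by Proposition
\ref{prop-filter}. Then $0\leq g_i\leq A^i$.

By the fundamental theorem of calculus, $g_{i-1}$ agrees almost everywhere with an integral
of indicators of boxes against a finite signed measure. So if $\epsilon$ in Proposition
\ref{prop-filter} is small enough, then for all boxes $I$ and all $\xi$,
\begin{equation}\label{e-step}
\Big|\int_I(g_i-g_{i-1})(y)\,e(-\xi\cdot y)\,dy\Big|\leq\epsilon_i(1+|\xi|)^{-\beta/2}.
\end{equation}

Let $\epsilon^*=\sum_i\epsilon_i$. By (\ref{e-step}), the measures $g_i\,dy$ converge weakly
to a measure $\nu$ of mass at least $1-\epsilon^*$. Since $\wh{g_0}(m)=0$ for
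$m\in\zz^n\setminus\{0\}$, we have $|\wh\nu(m)|\leq\epsilon^*|m|^{-\beta/2}$ for such $m$. For a
cube $Q$ of side $r\leq1$, (\ref{e-step}) with $\xi=0$ and the bound $g_i\leq A^i$ give
$$
\nu(Q)\leq r^n+\sum_i\min(\epsilon_i,A^ir^n)
\leq\Big(1+\sum_i\epsilon_i^{1-\alpha/n}A^i\Big)r^\alpha .
$$
If the $\epsilon_i$ are small enough, the probability measure $\mu=\nu/\nu([0,1]^n)$ obeys (A)
and (B) with the prescribed constants and with $B=0$.

Let $E=\supp\mu$, and suppose that $\phi_1v,\dots,\phi_kv$ are distinct points of $E$. They lie
in the interiors, relative to $[0,1]^n$, of the boxes of some tuple on our list. Let $F_j$ be
the functions used for that tuple. On $I_j$, every later density vanishes wherever $F_j$ does.
Hence $\phi_jv\in\supp F_j$ for all $j$, which contradicts (a).
\hfill$\square$

\end{document}
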